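\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\title{Filling functions of abelian-by-cyclic groups
\footnote{Keywords: higher Dehn function, filling volume, polycyclic group, ascending HNN extension.
Mathematics Subject Classification: 20F65, 20F16, 20F69, 53C23.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{stheo}{Theorem}
\renewcommand{\thestheo}{\Alph{stheo}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\def\proof{\par\medskip\noindent{\bf Proof.}\hskip1em}
\def\qed{~q.e.d.\par\medskip}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\M{{\bf M}}
\def\T{{\cal T}}
\def\l{\lambda}
\def\p{\partial}

\begin{document}
\maketitle

\begin{quote}
{\small ABSTRACT. We compute, up to logarithmic factors, the filling volume functions in all dimensions $k\ge2$ of the ascending HNN extensions of $\Z^n$ of exponential growth whose monodromy has no Jordan block on the unit circle. They are powers, and the exponent is obtained from the moduli of the eigenvalues by finitely many linear programs. As a consequence, in every dimension $k\ge2$, some polycyclic groups have a Dehn function with transcendental exponent.}
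\end{quote}

\section{Introduction}

\subsection{Motivation: a filling problem}

By a theorem of Y. Cornulier and R. Tessera, \cite{CT}, the Dehn function of a polycyclic group is either exponential or polynomially bounded. The simplest groups of the first kind are the fundamental groups of torus bundles over the circle with Anosov monodromy, see \cite{BG}. The length and area of loops retain nothing about the eigenvalues of the monodromy.

Cycles of higher dimension see more. Let $A$ be an $n\times n$ integer matrix with nonzero determinant, and let
$$
\Gamma_A=\langle \Z^n,s\mid sus^{-1}=Au,\ u\in\Z^n\rangle .
$$
These are the finitely presented torsion-free abelian-by-cyclic groups, \cite{BS}, \cite{FM}. The group $\Gamma_A$ is polycyclic when $|\det A|=1$. N. Brady and M. Forester, \cite{BF}, have shown that if $n=2$ and the eigenvalues satisfy $\alpha>1>\beta$ and $\alpha\beta>1$, then the second order Dehn function of $\Gamma_A$ is $v^{2+\log_\alpha\beta}$. Their groups are not polycyclic, and their cycles have codimension one in the model space.

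\bigskip

{\bf Question}. {\em What volume is needed to fill the $k$-cycles of volume $v$ in $\Gamma_A$, for a general matrix $A$ and $2\le k\le n$? Can the exponent of a polycyclic group be irrational?}

\bigskip

We answer the first question up to logarithmic factors, under a mild assumption on the eigenvalues of modulus one. The answer to the second is yes, already for a closed solvmanifold of dimension 5. Let
$$
A_1=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad
A_2=\begin{pmatrix}3&2\\1&1\end{pmatrix},\qquad
\theta=\frac{\log\frac{3+\sqrt5}{2}}{\log(2+\sqrt3)}=0.73\ldots
$$

\begin{theo}\label{first}
Let $A=A_1\oplus A_2$. Up to powers of $\log v$, the Dehn functions of the polycyclic group $\Z^4\rtimes_A\Z$ in dimensions $2$, $3$ and $4$ are
$$
v^{2-\theta},\qquad v^{\frac{3-\theta}{2-\theta}},\qquad v .
$$
The first two exponents are transcendental.
\end{theo}

The exponent $2-\theta$ arises as follows. Normalize the height $t$ so that three of the coordinates, $x$, $y$, $z$, are stretched by $e^{t}$, $e^{\theta t}$, $e^{-t}$. At height 0, take a box with sides $L$, $L$, $1$. Its four narrow faces have area $L$. Lower the two large faces to height $-\log L$, where they have become small. This produces a sphere of area about $L$. The box, lowered to the same height, has sides $1$, $L^{1-\theta}$, $L$ and volume $L^{2-\theta}$. One has to show that there is no better filling, and that no cycle is worse.

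\subsection{An open problem}

Jordan blocks for eigenvalues of modulus one are allowed below only when there are fewer than $k$ such eigenvalues. The remaining case includes the nilpotent groups $\Z^n\rtimes\Z$, and we have nothing to say about it. Nor do we determine the power of $\log v$. It cannot always be zero: for polycyclic $\Gamma_A$ of exponential growth and $k=n$, the filling function is $v\log v$, see \cite{Pi}.

\subsection{Filling functions}

Let a group act freely and cocompactly by isometries on a contractible piecewise Riemannian complex. The {\em filling volume} of an integral $k$-cycle is the infimum of the masses of the integral $(k+1)$-chains that it bounds. We denote by $F_k(v)$ the supremum of the filling volumes of the $k$-cycles of mass at most $v$. This function, often written $FV^{k+1}$, was introduced by M. Gromov, see \cite{Gr}.

Up to the usual equivalence of functions, $F_k$ depends only on the group. By the deformation theorem, it makes no difference whether one uses cellular, polyhedral or Lipschitz chains, see \cite{FF} and \cite{E}, chapter 10. Filling spheres by balls, one gets the Dehn function $\delta^k$. It is equivalent to $F_k$ for $k\ge3$, and $\delta^2\preceq F_2$, see \cite{ABDY}.

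\subsection{The exponent}\label{exponent}

The {\em weights} $\l_1,\ldots,\l_n$ are the logarithms of the moduli of the eigenvalues of $A$. Their sum is $\Lambda=\log|\det A|\ge0$. An index $l$ is {\em neutral} if $\l_l=0$, and $n_0$ is the number of neutral indices. We assume throughout that $n_0<n$, i.e. that $\Gamma_A$ has exponential growth. So there is a positive weight, and if $\Lambda=0$ there is also a negative one.

For $D\subset\{1,\ldots,n\}$, let $K(D)$ be the exterior algebra of $\Z^D$, with its basis $(e_I)_{I\subset D}$ and the antiderivation $\p$ such that $\p e_l=1$. This is the augmented chain complex of a simplex, graded by $|I|$. For $a\in\R^D$, write $a_I=\sum_{l\in I}a_l$.

\begin{defi}\label{adm}
A pair $a,b\in[0,+\infty)^D$ is {\em admissible} if
\begin{enumerate}
\item there is $\tau\ge0$ such that $b_l-a_l=\tau\l_l$ for all $l\in D$;
\item $a_i=0$ for some $i\in D$;
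\item in case $\Lambda=0$, also $b_j=0$ for some $j\in D$.
\end{enumerate}
The {\em level} of a set $I$ is $\psi(I)=\max(a_I,b_I)$. The level $\psi(c)$ of $c=\sum c_Ie_I$ is the largest level of a set $I$ with $c_I\ne0$, and $\psi(0)=0$. For a cycle $S\in K_{k-1}(D)$, let $\nu(S)$ be the least level of a chain $U\in K_k(D)$ with $\p U=S$. The {\em exponent} $E_k$ is the least number $E\ge1$ such that
$$
\nu(S)\le E\,\psi(S)
$$
for all $D$, all admissible pairs and all cycles $S\in K_{k-1}(D)$.
\end{defi}

\begin{stheo}\label{A}
Let $2\le k\le n$. Assume that $n_0<k$, or that $A$ has no nontrivial Jordan block for an eigenvalue of modulus one. Then there is a constant $C$ such that the filling function of $\Gamma_A$ satisfies, for large $v$,
$$
v^{E_k}(\log v)^{-C}\le F_k(v)\le v^{E_k}(\log v)^{C}.
$$
Furthermore, $1\le E_k\le1+1/\lfloor k/2\rfloor$, and $E_k$ is the largest of the values of finitely many linear programs with coefficients $0$, $\pm1$, $\pm\l_l$.
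\end{stheo}

For $k>n$, the model space contains no nonzero $k$-cycle. In the extreme dimensions, the linear programs can be solved by hand.

\begin{stheo}\label{B}
\begin{enumerate}
\item If $\Lambda=0$, then $E_n=1$. If $\Lambda>0$ and $n\ge2$, then
$$
E_n=\frac{N}{N-1},\qquad N=\sum_{l=1}^n\max\Big(1,\frac{\l_l}{\Lambda}\Big).
$$
\item If $\Lambda=0$ and $n\ge3$, then
$$
E_{n-1}=\frac{N}{N-1},\qquad N=\frac n2+\frac12\min_{x\ge0}\sum_{l=1}^n\big|1-x|\l_l|\big|.
$$
\item Let $\Lambda=0$. Let $p_1\le p_2\le\cdots\le p$ be the nonnegative weights, and $q_1\le q_2\le\cdots\le q$ the absolute values of the nonpositive weights. Put
$$
\varepsilon_+=\frac{q-p_1}{\min(p_2,q)},\qquad \varepsilon_-=\frac{p-q_1}{\min(q_2,p)},
$$
with $\varepsilon_+=0$ (resp. $\varepsilon_-=0$) if the first (resp. second) list has only one term, and with value $+\infty$ if the denominator vanishes. Then
$$
E_2=1+\min\{1,\max(0,\varepsilon_+,\varepsilon_-)\}.
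$$
In this case, Theorem \ref{A} holds for $\delta^2$ as well as for $F_2$.
\end{enumerate}
\end{stheo}

Item 1 gives back the exponents of \cite{BF}, for $2\times2$ matrices and for their sums with an identity matrix. In those cases the result of \cite{BF} is more precise, since it has no logarithmic factor. Earlier estimates of $\delta^2$ for HNN extensions are due to X. Wang and S. Pride, \cite{WP}. H. Bennett, \cite{Be}, has studied a related invariant, the volume distortion of $\Z^n$ in $\Gamma_A$. To our knowledge, the exponents in the intermediate dimensions $2\le k<n$ had not been determined, and no polycyclic group was known to have an irrational one.

\subsection{Case of polycyclic groups}

\begin{cor}\label{poly}
For every $k\ge2$, some group $\Z^n\rtimes\Z$ has a Dehn function $\delta^k$ with transcendental exponent, and the bound $1+1/\lfloor k/2\rfloor$ of Theorem \ref{A} is attained by another one. For $k=2$, the transcendental exponents of these groups are dense in $[1,2]$.
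\end{cor}

\subsection{Method}

The group $\Gamma_A$ acts on the product of a tree and $\R^n$, and the vertical flow multiplies the volume of a coordinate face $e_I$ by $e^{t\l_I}$. We split a chain according to the sign of $\l_I$, and push each part along the flow in the direction that contracts it. This is the splitting used by P. Pansu, \cite{Pa}, for $L^p$ differential forms on semi-direct products. Here it straightens a cycle into a vertical tube with two caps. The cross-section of the tube is controlled by the metrics at both ends at once, which explains the maximum in the definition of $\psi$.

For this to work with integer coefficients, the cycle must be carried by a single box. We reduce to that case by a random deformation onto a rectangular grid, in the manner of \cite{FF}, \cite{Wh} and \cite{Gu}, followed by a Haar decomposition in each coordinate separately. Sums over scales appear in the filling inequalities of R. Young, \cite{Y}; here each coordinate has its own scale. The number of scales is a power of the height of the cycle, so the cycle is first cut into pieces of logarithmic height. This is the step that needs $k\ge2$.

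For the lower bound, we build a tube from an extremal admissible pair, and we straighten an arbitrary filling of it by the same lemma. When the tree branches, one cap is replaced by a second copy of the tube, as in \cite{BF}.

\section{The upper bound}

We write $E=E_k$. The letter $C$ denotes constants that depend only on $A$.

\subsection{Filling in a simplex}

Since $\p(e_l\wedge S)=S$ for a cycle $S$, we always have
\begin{equation}\label{cone}
\nu(S)\le\psi(S)+\max(a_l,b_l)\qquad\hbox{for all } l\in D.
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item $E\le1+1/\lfloor k/2\rfloor$.
\item If $\nu(S)>\psi(S)$, then, with the notation of Definition \ref{adm}, $\tau>0$, $\l_i>0$, and $\l_j<0$ in case $\Lambda=0$.
\item $E$ is the largest of the values of finitely many linear programs. If $E>1$, there are an admissible pair and a cycle $S$ with $\psi(S)\le1$ and $\nu(S)=E$.
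\item If $n_0\ge k$, then $E\ge k/(k-1)$.
\end{enumerate}
\end{lemma}

\proof
1. Let $R$ be a set with $S_R\ne0$. It has $k-1$ elements. At least $\lfloor k/2\rfloor$ of them satisfy $a_l\ge b_l$, or at least $\lfloor k/2\rfloor$ of them satisfy $b_l\ge a_l$. Hence one of them has $\max(a_l,b_l)\le\psi(S)/\lfloor k/2\rfloor$. Apply (\ref{cone}).

2. By (\ref{cone}), no index has $a_l=b_l=0$. So $\tau\l_i=b_i>0$ and $-\tau\l_j=a_j>0$.

3. By homogeneity, we maximize $\nu(S)$ under the constraint $\psi(S)\le1$. Fix $D$, $i$, $j$ and $S$. The constraints define a closed polyhedron in the variables $(a,b,\tau)$. On it, $\nu(S)$ is a minimum of maxima of finitely many linear forms, and it is bounded by item 1. So it attains its maximum, which is computed by finitely many linear programs. The cycle $S$ enters only through its support and the list of the supports of its fillings, which leaves finitely many cases.

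4. Let $D$ consist of a set $D_0$ of $k$ neutral indices, an index $i$ of positive weight and, if $\Lambda=0$, an index $j$ of negative weight. Take $a_l=b_l=1$ on $D_0$, $a_i=b_j=0$, and $\tau$ large. Then $S=\p e_{D_0}$ has level $k-1$, whereas every set with $k$ elements has level at least $k$.\qed

Put $|c|_\psi=\sum_I|c_I|e^{\psi(I)}$. The next lemma is where the coefficients have to be integers.

\begin{lemma}\label{weighted}
For every admissible pair, every cycle $S\in K_{k-1}(D)$ bounds a chain $U$ with $|U|_\psi\le C|S|_\psi^{E}$.
\end{lemma}

\proof
List the subsets $R_1,R_2,\ldots$ of $D$ with $k-1$ elements by nondecreasing level. The coefficients on $R_r$ of the cycles supported in $\{R_1,\ldots,R_r\}$ form a subgroup of $\Z$. Let $z_r$ be such a cycle whose coefficient generates this subgroup, with $z_r=0$ if the subgroup is trivial. By definition of $E$, $z_r$ bounds a chain $u_r$ of level at most $E\psi(R_r)$.

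We can choose $z_r$ depending only on the ordering, and $u_r$ depending only on $z_r$ and on the family of sets of level at most $E\psi(R_r)$. There are finitely many possibilities, so the coefficients of $z_r$ and $u_r$ are bounded by $C$.

Eliminating the coefficients of $S$ from the last one down, we get $S=\sum m_rz_r$ with integers $|m_r|\le C\sum_{r'\ge r}|S_{R_{r'}}|$. Hence $|m_r|e^{\psi(R_r)}\le C|S|_\psi$. Let $U=\sum m_ru_r$. Since $|m_r|\le|m_r|^E$,
$$
|U|_\psi\le C\sum_r\big(|m_r|e^{\psi(R_r)}\big)^E\le C|S|_\psi^E .
$$
\qed

\subsection{The model space}\label{model}

The group $\Gamma_{A^2}$ has index 2 in $\Gamma_A$, and $E$ does not change when the weights are doubled. So we may assume that $A=e^B$ for a real matrix $B$.

Let $\T$ be the tree with a height function $t$ in which the vertices have integer heights, and every vertex has one edge going up and $\det A$ edges going down. Thus $\T$ is a line if and only if $\Lambda=0$. The group $\Gamma_A$ acts freely and cocompactly by isometries on
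$$
X=\T\times\R^n,\qquad g=dt^2+|e^{tB}dx|^2,
$$
see \cite{FM}. The action is affine in the coordinates $(t,x)$. We work with integral polyhedral chains in these coordinates, and denote their mass by $\M$.

Choose orthonormal coordinates $x_1,\ldots,x_n$ in which $B$ is in real Jordan form, $x_l$ having weight $\l_l$. For $T\ge2$, on the slab $X_T=\{|t|\le T\}$, the metric $g$ is $T^C$-bilipschitz to
$$
g_0=dt^2+\sum_le^{2\l_lt}dx_l^2 .
$$
Heights can be shifted by any integer, using isometries that are affine in $(t,x)$. If there is no Jordan block on the unit circle, the neutral coordinates form a Euclidean factor of $g$, and these isometries can be chosen to fix them.

\subsection{Box complexes}

\begin{example}
Case of {\rm Sol}.
\end{example}
Let $n=2$ and $\l_1=-\l_2=1$. Take a square with sides $L>1$ at height 0. Its two sides parallel to $x_1$ have length 1 at height $-\log L$, and the two others have length 1 at height $\log L$. Placing them there and joining the corners vertically, one gets the familiar short loop of large area. The faces of a box thus move in parallel families, one for each set of directions. This suggests the following definition.

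\begin{defi}
A {\em box complex} is given by a subset $D\subset\{1,\ldots,n\}$, a box
$$
\prod_{l\in D}[y_l,y_l+L_l]\times\prod_{l\notin D}\{y_l\}\subset\R^n,
$$
and either a vertical line $\gamma$ of $\T$ or a {\em fork}, i.e. two vertical lines $\gamma$, $\gamma'$ that coincide exactly at heights $t\ge t_0$. It is the tensor product of the complex of polyhedral chains of $\R$ with $K(D)$. In the case of a fork, one divides by the chains supported in $t\ge t_0$.
\end{defi}

A box complex maps to the chains of $X$. In the factor $l\in D$, send $e_l$ to $[y_l,y_l+L_l]$ and $1$ to $[y_l+L_l]-[y_l]$. Send a chain $\sigma$ of $\R$ to $\gamma(\sigma)$, or to $\gamma(\sigma)-\gamma'(\sigma)$ for a fork. This is a chain map, and we use the same letter for a chain and its image.

An $m$-chain of a box complex can be written
$$
Z=\sum_t[t]\times Z_t+\int S(t)\,dt .
$$
The {\em horizontal parts} $Z_t\in K_m(D)$ vanish for all but finitely many $t$. The {\em slice} $S(t)\in K_{m-1}(D)$ is a compactly supported step function, and the integral stands for the corresponding sum of chains $[t,t']\times c$. We have
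\begin{equation}\label{move}
\p([t,t']\times c)=[t']\times c-[t]\times c-[t,t']\times\p c .
\end{equation}
So $\p Z$ has horizontal parts $\p Z_t-S(t^+)+S(t^-)$ and slices $-\p S(t)$. In particular, a cycle is determined by its horizontal parts, and adding the boundary (\ref{move}) {\em moves} $c$ from height $t$ to height $t'$.

Put $s_l(t)=\log L_l+\l_lt$, and
$$
|c|_t=\sum_I|c_I|e^{s_I(t)},\qquad \|Z\|=\sum_t|Z_t|_t+\int|S(t)|_t\,dt .
$$
The $g_0$-mass of $Z$ is at most $2^{n+1}\|Z\|$. For $l\in D$, the {\em cone operator}
$$
\kappa_l(\sigma\times c)=(-1)^{\dim\sigma}\sigma\times(e_l\wedge c)
$$
satisfies $\p\kappa_l+\kappa_l\p=1$. It multiplies norms at height $t$ by at most $e^{s_l(t)}$.

\subsection{Straightening}

\begin{lemma}\label{straight}
Let $Z$ be a chain of any degree in a box complex. Let $[t_-,t_+]$ be an interval of length greater than $2$ on which all $s_l$ are nonnegative, with $t_+\le t_0$ in the case of a fork. Assume that $\p Z$ has no horizontal part in $(t_-,t_+)$. Define levels using $a=s(t_-)$ and $b=s(t_+)$. Then there are $t_1\in(t_-,t_-+1)$, $t_2\in(t_+-1,t_+)$ and a chain $W$ with $\|W\|\le(t_+-t_-)\|Z\|$ such that
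$$
Z+\p W=Z'+[t_1,t_2]\times S+Z'' ,
$$
where $Z'$ lies in $t\le t_1$, $Z''$ lies in $t\ge t_2$, and
$$
\|Z'\|+\|Z''\|\le\|Z\|,\qquad |S|_\psi\le C\|Z\|,\qquad \p S=\p S(t_1).
$$
\end{lemma}

\proof
By averaging, choose generic $t_1$ and $t_2$ with $|S(t_r)|_{t_r}\le\|Z\|$ for $r=1,2$. For $t_1<t<t_2$, write $Z_t=Z_t^++Z_t^-$, where $Z_t^+$ collects the faces with $\l_I\ge0$. Move $Z_t^+$ down to $t_1$ and $Z_t^-$ up to $t_2$, i.e. let
$$
W=\sum_{t_1<t<t_2}\big([t,t_2]\times Z_t^--[t_1,t]\times Z_t^+\big).
$$
Norms do not increase along these moves. This gives the bounds on $W$, $Z'$ and $Z''$.

By hypothesis, $S(t)$ jumps by $\p Z_t$ at each height $t\in(t_1,t_2)$. So the slice of $Z+\p W$ is constant on $(t_1,t_2)$, equal to
$$
S=S(t_1)+\sum_t\p Z_t^+=S(t_2)-\sum_t\p Z_t^- .
$$
Since all $s_l\ge0$, we have $|\p c|_t\le n|c|_t$ for $t\in[t_-,t_+]$. The first expression gives $|S|_{t_1}\le C\|Z\|$, and the second gives $|S|_{t_2}\le C\|Z\|$. Finally, $|S|_\psi\le C(|S|_{t_1}+|S|_{t_2})$.\qed

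\begin{prop}\label{boxfill}
Let $T\ge2$. Consider a box complex in which $|\log L_l|\le CT$ for all $l\in D$, $L_l\ge1$ for neutral $l\in D$, and $|t_0|\le T$ in the case of a fork. Every $k$-cycle $Z$ supported in $|t|\le T$ bounds a chain supported in $|t|\le C'T$, of norm at most $C'T(\|Z\|+\|Z\|^E)$. Here $C'$ depends only on $C$ and $A$.
\end{prop}

\proof
Let $t_-$ be the largest zero of an increasing function $s_l$, say $s_i(t_-)=0$. Let $t_+$ be the smallest among $t_0$ and the zeros of the decreasing functions $s_l$. If there is no such number, put $t_-=-\infty$, resp. $t_+=+\infty$. When finite, $t_-$ and $t_+$ are $O(T)$.

A cycle $Y$ supported in $t\le t_-+2$ is filled by $\kappa_iY$, of norm at most $C\|Y\|$. A cycle supported in $t\ge t_+-2$ also has a filling of norm at most $C\|Y\|$. Use $\kappa_j$ if $s_j(t_+)=0$, and move all horizontal parts to height $t_0$ if $t_+=t_0$. We call these two kinds of cycles {\em low} and {\em high}.

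{\em Both $t_\pm$ are finite and $t_+-t_->2$.} The pair $a=s(t_-)$, $b=s(t_+)$ is admissible, since there are no forks when $\Lambda=0$. Apply Lemma \ref{straight}. The chain $S$ is a cycle, and by Lemma \ref{weighted} it bounds a chain $U$ with $|U|_\psi\le C\|Z\|^E$. For $t\in[t_-,t_+]$ we have $|U|_t\le|U|_\psi$. By (\ref{move}),
$$
Z+\p W+\p([t_1,t_2]\times U)=(Z'-[t_1]\times U)+(Z''+[t_2]\times U).
$$
This is the sum of a low cycle and a high cycle, of norms at most $C(\|Z\|+\|Z\|^E)$.

{\em Both are finite and $t_+-t_-\le2$.} Choose a generic $t_1\in(t_-,t_-+1)$ with $|S(t_1)|_{t_1}\le\|Z\|$. The part of $Z$ below $t_1$, minus $[t_1]\times(e_i\wedge S(t_1))$, is a low cycle. The rest of $Z$ is a high cycle. Both have norm at most $C\|Z\|$.

{\em Exactly one is finite.} If it is $t_+$, no weight in $D$ is positive. Move up to $t_+$ the horizontal parts that lie below it. This costs at most $CT\|Z\|$ and leaves a high cycle of norm at most $\|Z\|$. If it is $t_-$, move down to $t_-$ the horizontal parts that lie above it.

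{\em Neither is finite.} Then $D$ is neutral and there is no fork. If $Z\ne0$, it has a horizontal face $e_I$ with $|I|=k$. So $n_0\ge k$, and some $l\in I$ has $1\le L_l\le\|Z\|^{1/k}$. The filling $\kappa_lZ$ has norm at most $\|Z\|^{1+1/k}$, which is at most $\|Z\|^E$ by Lemma \ref{basic}.4.\qed

\subsection{Deformation onto a grid}

A chain is {\em $h$-cubical in direction $l$} if it is a sum of products of a vertex or an edge of the subdivided line $h\Z$, in the coordinate $x_l$, with a chain in the other variables. The following is a form of the deformation theorem in one coordinate.

\begin{lemma}\label{snap}
Consider a metric $w(t)^2dx_l^2+g'$, where $g'$ does not involve $x_l$. Let $Z$ be a chain and $h>0$. There are operators $P$ and $H$, defined on $Z$ and $\p Z$, such that
$$
Z-PZ=\p HZ+H\p Z,\qquad \p PZ=P\p Z,
$$
$PZ$ is $h$-cubical in direction $l$, and
$$
\M(PZ)\le2\M(Z),\qquad \M(HZ)\le h\,(\max_Zw)\,\M(Z).
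$$
These operators change only the coordinate $x_l$. The operator $P$ fixes chains that are already $h$-cubical in direction $l$, and it preserves cubicality in the other directions.
\end{lemma}

\proof
Choose a generic $y\in(0,h)$. Let $Z_m$ be the part of $Z$ between the walls $x_l=y+(m-1)h$ and $x_l=y+mh$, and let $\Sigma_m$ be the slice of $Z$ by the second wall. Let $\pi_m$ be the projection onto $x_l=mh$. Let $\Pi_m$ be the prism operator of the straight homotopy from $\pi_m$ to the identity. Put $HZ=\sum\Pi_mZ_m$, and define $P$ by the homotopy formula. Since $\p Z_m=(\p Z)_m+\Sigma_m-\Sigma_{m-1}$,
$$
PZ=\sum_m\pi_mZ_m+\sum_m(\Pi_m-\Pi_{m+1})\Sigma_m .
$$
The chain $(\Pi_m-\Pi_{m+1})\Sigma_m$ is the product of the edge $[mh,(m+1)h]$ with $\Sigma_m$. The first sum has mass at most $\M(Z)$. Since $|\nabla x_l|=1/w$, the coarea inequality shows that the mass of the second sum is at most $\M(Z)$ on average over $y$. The bound on $HZ$ is immediate. If $Z$ is $h$-cubical in direction $l$, all the prisms in $HZ$ and $H\p Z$ are degenerate, so $PZ=Z$.\qed

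\subsection{Decomposition into boxes}

\begin{prop}\label{decomp}
Let $T\ge2$ be an integer and $1\le h\le e^T$. Let $Z$ be a $k$-chain in $X_T$ of mass at most $e^T$, whose boundary lies in $\{|t|=T\}$. Assume that $h=1$, or that $Z$ is $h$-cubical in the neutral directions. Then
$$
Z=\p W+Z^\p+\sum_\alpha Z_\alpha,\qquad \M(W)+\sum_\alpha\|Z_\alpha\|\le T^C\M(Z),
$$
where all chains lie in $X_T$, and
\begin{enumerate}
\item each $Z_\alpha$ belongs to a box complex as in Proposition \ref{boxfill}, with $L_l\ge h$ for neutral $l\in D$;
\item $Z^\p$ and the boundaries $\p Z_\alpha$, taken in the box complexes, lie in $\{|t|=T\}$, and they vanish if $Z$ is a cycle.
\end{enumerate}
The constants do not depend on $h$.
\end{prop}

\proof
We may measure masses with $g_0$. Put $h_l=e^{-|\l_l|T}$ if $l$ is not neutral, and $h_l=h$ otherwise. Apply Lemma \ref{snap} with mesh $h_l$ in each direction in which $Z$ is not yet $h_l$-cubical. In these directions $h_le^{\l_lt}\le1$ on $X_T$. This gives $W$, $Z^\p$, and a chain
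$$
Z'=Z-\p W-Z^\p=\sum_Qc_Q\times Q
$$
of mass at most $2^n\M(Z)$. Here the $Q$ are cells of the grid $\prod h_l\Z$, and the $c_Q$ are chains of $\T$.

At most $e^{CT}$ cells occur in this sum. Indeed, at every height in $[-T,T]$, a cell has volume at least $e^{-CT}$. This bounds the number of $k$-cells. If a $(k-1)$-cell $Q$ occurs and is not a face of one of them, then $\p c_Q$ lies in $\{|t|=T\}$, so $c_Q$ has length at least 1. This bounds the number of the other cells.

We now decompose the identity of each tensor factor into chain maps.

{\em The factor $h_l\Z$.} Fix $m_*\le CT$ such that $2^{m_*}$ is more than $4n$ times the number of cells. Choose $y$ uniformly in $h_l\{0,\ldots,2^{m_*}-1\}$, independently for each $l$, and let $G_m=y+2^mh_l\Z$. Rounding a vertex down to $G_m$ extends to a chain map $R_m$. It sends an edge to 0, unless the right endpoint of the edge is in $G_m$, in which case it sends it to the interval of length $2^mh_l$ with the same right endpoint. Write
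$$
1=R_{m_*}+\sum_{0\le m<m_*}(R_m-R_{m+1}).
$$
For $z\in G_{m+1}$, let $J_z=[z,z+2^mh_l]$. The map $R_m-R_{m+1}$ sends a vertex to 0 or to one $\p J_z$. It sends an edge to 0, or, with probability $2^{-m}$, to one $\pm J_z$. So it is a sum, indexed by $z$, of chain maps to the complexes spanned by $J_z$ and $\p J_z$. These are the factors with $l\in D$ of our box complexes. Give $\p J_z$ norm 1 and $J_z$ its length. Then, on average, the total norm of the image of a cell is at most the norm of the cell.

With probability at least $3/4$, in every direction, $R_{m_*}$ kills all the edges that occur in $Z'$. Its values are then single vertices. These are the factors with $l\notin D$.

{\em The factor $\T$.} Choose a preferred edge below each vertex. For an integer $m$, let $\Phi_m:\T\to\T$ be the height preserving map that fixes the points above height $m$, and sends the subtree below each vertex of height $m$ onto the ray of preferred edges issued from this vertex. On $\{|t|\le T\}$,
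$$
1=\Phi_T+\sum_{-T\le m<T}(\Phi_m-\Phi_{m+1}).
$$
The map $\Phi_T$ is a sum of chain maps to vertical lines, one for each vertex of height $T$. The map $\Phi_m-\Phi_{m+1}$ is a sum of chain maps to forks with $t_0=m+1$, one for each non-preferred edge between heights $m$ and $m+1$. The map attached to such an edge keeps the part of a chain that lies on or below the edge, and records its heights. For each $m$, the total norm does not increase.

Take the tensor product of these decompositions and apply it to $Z'$. There are $(2T+1)(m_*+1)^n\le T^C$ choices of scales. For each of them, the expected total norm of the terms with values in box complexes is at most $\M(Z')$. By Markov's inequality, there is a choice of the shifts $y$ for which the sum of all these norms is at most $T^C\M(Z')$, and for which the maps $R_{m_*}$ kill all edges. All our maps are chain maps that preserve heights, which gives item 2.\qed

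\subsection{Cutting}

For a generic height $t_*$, the slice of a chain $Z$ of $X$ is
$$
\langle Z,t_*\rangle=\p(Z|_{t<t_*})-(\p Z)|_{t<t_*}.
$$
It satisfies $\langle\p W,t_*\rangle=-\p\langle W,t_*\rangle$. In a box complex, it equals $[t_*]\times S(t_*)$.

Let $v$ be large. Put $T=\lceil C_0\log v\rceil$, where $C_0$ is such that $T\ge2\log v$, and $|\l_l|(T-2)\ge2\log v$ for all non-neutral $l$. Put
$$
h=1\quad\hbox{if }n_0<k,\qquad h=(T^{C_1}v)^{1/(k-1)}\quad\hbox{if }n_0\ge k,
$$
where $C_1$ is larger than the constant of Proposition \ref{decomp}. For large $v$, we have $h\le T^{C_1}v\le v^2\le e^T$.

\begin{lemma}\label{cut}
Let $Z$ be as in Proposition \ref{decomp}, with these values of $T$ and $h$, and with $\M(Z)\le2^nv$. There are $t_*\in(0,1)$ and a chain $Y$ in $X_T$ such that $\p Y=\langle Z,t_*\rangle$ and $\M(Y)\le T^C\M(Z)$.
\end{lemma}

\proof
Decompose $Z$ by Proposition \ref{decomp}, and let $S_\alpha(t)$ be the slices of $Z_\alpha$. They are cycles for $|t|<T$. By the coarea inequality, there is a generic $t_*\in(0,1)$ with
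$$
\M\langle W,t_*\rangle+\sum_\alpha|S_\alpha(t_*)|_{t_*}\le T^C\M(Z)<T^{C_1}v .
$$
Fix $\alpha$ such that $S_\alpha(t_*)\ne0$.

This cycle involves a face $e_R$ such that $R$ contains a non-neutral index. Indeed, if $n_0<k$, there is at most one neutral set $R$ with $k-1$ elements, and a nonzero multiple of $e_R$ is not a cycle, since $k\ge2$. If $n_0\ge k$, a neutral face has norm at least $h^{k-1}=T^{C_1}v$, so it cannot occur.

Now $s_R(t_*)\le2\log v$, and $s_l\ge0$ for neutral $l$. So some non-neutral $l\in R$ has $s_l(t_*)\le2\log v$. By the choice of $T$, $s_l\le0$ on one of the intervals $(-T,-T+1)$, $(T-1,T)$. Choose a generic $t'$ in this interval with $|S_\alpha(t')|_{t'}\le\|Z_\alpha\|$. Let $Y_\alpha$ be the part of $Z_\alpha$ between $t'$ and $t_*$, with a minus sign if $t'>t_*$, plus the cap $[t']\times(e_l\wedge S_\alpha(t'))$. Then $\p Y_\alpha=[t_*]\times S_\alpha(t_*)$ and $\|Y_\alpha\|\le2\|Z_\alpha\|$.

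The chain $Y=\sum Y_\alpha-\langle W,t_*\rangle$ has the required properties.\qed

\subsection{Proof of the upper bound in Theorem \ref{A}}

Let $Z$ be a $k$-cycle of mass at most $v$, and let $T$ and $h$ be as above.

If $n_0\ge k$, the hypothesis of Theorem \ref{A} implies that the neutral coordinates form a Euclidean factor of $X$. Apply Lemma \ref{snap} with mesh $h$ in each of them. The homotopy has mass at most $Chv\le T^Cv^{k/(k-1)}$, which is at most $T^Cv^E$ by Lemma \ref{basic}.4. So we may assume that $Z$ is $h$-cubical in the neutral directions, with $\M(Z)\le2^nv$.

For each $r\in\Z$, apply Lemma \ref{cut} to the part of $Z$ in the slab $|t-2rT|\le T$, after a shift of heights. We get $t_r\in(2rT,2rT+1)$ and a chain $Y_r$ in this slab, with $\p Y_r=\langle Z,t_r\rangle$ and $\sum\M(Y_r)\le T^Cv$. The chains
$$
Z_r=Z|_{t_r<t<t_{r+1}}+Y_r-Y_{r+1}
$$
are cycles. All but finitely many vanish, their sum is $Z$, and $\sum\M(Z_r)\le T^Cv$.

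The cycle $Z_r$ lies in the slab $|t-(2r+1)T|\le2T$. Shift heights, and apply Proposition \ref{decomp} with $2T$ in place of $T$ and with $h=1$. Up to a boundary of cost $T^C\M(Z_r)$, the cycle $Z_r$ is a sum of cycles $Z_{r,\alpha}$ of box complexes. Fill each of them by Proposition \ref{boxfill}. The fillings stay at heights $O(T)$, where $g$ and $g_0$ are $T^C$-bilipschitz. Since $E\ge1$, the total mass used is at most
$$
T^Cv^E+T^C\sum_{r,\alpha}\big(\|Z_{r,\alpha}\|+\|Z_{r,\alpha}\|^E\big)\le T^Cv^E .
$$
As $T\le C\log v$, this is the required bound.\qed

\section{Cycles that are hard to fill}

\subsection{Proof of the lower bound in Theorem \ref{A}}\label{lower}

By Stokes' formula, the multiples of the boundary of a small $(k+1)$-simplex have filling volume at least proportional to their mass. This settles the case $E=1$.

Assume $E>1$. By Lemma \ref{basic}, there are an admissible pair $(a,b)$ and a cycle $S\in K_{k-1}(D)$ with $\psi(S)\le1$, $\nu(S)=E$ and $\tau>0$. We fix them once and for all. Let $\rho$ be large and $t_-=-\rho\tau$. Consider the box with a corner at the origin and sides $L_l=e^{\rho b_l}$, $l\in D$. Then $s(t_-)=\rho a$ and $s(0)=\rho b$.

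If $\Lambda=0$, use the line $\T$ and the cycle
\begin{equation}\label{tube}
Z=[t_-]\times(e_i\wedge S)+[t_-,0]\times S-[0]\times(e_j\wedge S).
\end{equation}
If $\Lambda>0$, use a fork with $t_0=0$, and omit the last term. Since $a_i=0$, and $b_j=0$ in the first case, $\|Z\|\le C\rho e^\rho$. So $\M(Z)\le\rho^Ce^\rho$.

Let $W$ be any chain of $X$ with $\p W=Z$. We transform it into a chain of the box complex over a line, in three steps.

First, keep the part of $W$ at heights in $(t_-,0)$ that lies on or below the edge of $\gamma$ between heights $-1$ and $0$. This region is a connected component of the open slab, and it does not meet $\gamma'$. Project to $\R\times\R^D$, using the coordinates $t$ and $(x_l)_{l\in D}$. The resulting chain has $g_0$-mass at most $\rho^C\M(W)$. At heights in $(t_-,0)$, its boundary is the tube $[t_-,0]\times S$.

Second, apply the operator $P$ of Lemma \ref{snap}, with mesh $L_l$, in each direction $l\in D$. It commutes with $\p$ and fixes the tube.

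Third, in each factor $L_l\Z$, send the edge $[0,L_l]$ to $e_l$, the other edges to 0, the vertices $x_l>0$ to $1$, and the other vertices to 0. This is a chain map. It does not increase norms, and it is a left inverse of the map from the box complex to $X$.

We obtain a $(k+1)$-chain $W'$ of the box complex, with $\|W'\|\le\rho^C\M(W)$, whose boundary is $[t_-,0]\times S$ at heights in $(t_-,0)$. So its slices there have boundary $-S$, and Lemma \ref{straight} applies to $W'$ on $[t_-,0]$. It gives $U\in K_k(D)$ with
$$
\p U=-S,\qquad \sum_I|U_I|e^{\rho\psi(I)}\le C\|W'\| .
$$
Since $\nu(S)=E$, some set $I$ with $U_I\ne0$ has $\psi(I)\ge E$. Hence $\M(W)\ge\rho^{-C}e^{\rho E}$.

Given $v$, take $\rho=\log v-C\log\log v$, so that $\M(Z)\le v$. The lower bound follows. The last assertion of Theorem \ref{A} is contained in Lemma \ref{basic}.\qed

\subsection{Top dimension}

We turn to Theorem \ref{B}. The following observation will be used twice.

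\begin{rem}\label{full}
Case where $D$ is small.
\end{rem}
If $|D|<k$, there is no nonzero cycle in $K_{k-1}(D)$. If $|D|=k$, a nonzero cycle $S$ is a multiple of $\p e_D$, and $\nu(S)=\max(a_D,b_D)$. If moreover $\Lambda=0$, the faces omitting $i$ and $j$ give $\psi(S)\ge a_D$ and $\psi(S)\ge b_D$, so $\nu(S)\le\psi(S)$. In particular, $E_n=1$ when $\Lambda=0$.

\begin{prop}\label{top}
If $\Lambda>0$ and $n\ge2$, then $E_n=N/(N-1)$, where $N=\sum_l\max(1,\l_l/\Lambda)$.
\end{prop}

\proof
We may take $D=\{1,\ldots,n\}$ and $S=\p e_D$. Then $\nu(S)=b_D=a_D+\tau\Lambda$. Let $\eta=\nu(S)-\psi(S)$. The face omitting $l$ gives $b_l\ge\eta$. The face omitting $i$ gives $a_D\le\psi(S)$, i.e. $\tau\Lambda\ge\eta$. As $b_l\ge\tau\l_l$, we get $b_l\ge\eta\max(1,\l_l/\Lambda)$. So $\nu(S)\ge N\eta$, which means that $\nu(S)\le\frac N{N-1}\psi(S)$.

Conversely, let $\tau=\max(1/\Lambda,1/\max_l\l_l)$, $b_l=\max(1,\tau\l_l)$ and $a_l=b_l-\tau\l_l$. This pair is admissible, and $b_D=N$. Since $a_D\le N-1$ and all $b_l\ge1$, we have $\psi(S)\le N-1$.\qed

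\subsection{Codimension two}

\begin{prop}\label{codim}
Let $\Lambda=0$ and $n\ge3$. Put $f(x)=\sum_l\big|1-x|\l_l|\big|$ and $N=\frac12(n+\min_{x\ge0}f(x))$. Then $E_{n-1}=N/(N-1)$.
\end{prop}

\proof
By Remark \ref{full}, we may take $D=\{1,\ldots,n\}$. Put $V=a_D=b_D$. Write $\p e_D=\sum_l\sigma_le_{D\setminus l}$, with signs $\sigma_l$. A filling of $S$ has the form $U=\sum_lu_l\sigma_le_{D\setminus l}$. The other fillings are obtained by adding a constant to all the $u_l$. The coefficient of $S$ on $D\setminus\{l,m\}$ is $\pm(u_l-u_m)$.

Assume that $\nu(S)>\psi(S)$, and let $\eta=V-\psi(S)$. As $\nu(S)\le V$, we have $\eta>0$. If $u_l\ne u_i$, the face $D\setminus\{l,i\}$ gives $\psi(S)\ge V-a_l$, i.e. $a_l\ge\eta$. Likewise, $u_l\ne u_j$ implies $b_l\ge\eta$.

If $u_i=u_j$, we can make both zero. Then every $l$ with $u_l\ne0$ has $\min(a_l,b_l)\ge\eta$, so $\psi(U)\le\psi(S)$, a contradiction. Hence $u_i\ne u_j$, and every $l$ satisfies $\max(a_l,b_l)\ge\eta$. It follows that
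$$
a_l+b_l\ge\max\big(2\eta-\tau|\l_l|,\ \tau|\l_l|\big)=\eta+\big|\eta-\tau|\l_l|\big| .
$$
Summing over $l$ gives $V\ge N\eta$. Therefore $\nu(S)/\psi(S)\le V/(V-\eta)\le N/(N-1)$.

Conversely, the positive weights and the negative weights have the same total absolute value. So $f$ is nonincreasing as long as $x\max_l\l_l<1$, and also as long as $x\max_l(-\l_l)<1$. It thus attains its minimum at a point $\tau$ where both products are at least 1. Define $a$ and $b$ by
$$
b_l-a_l=\tau\l_l,\qquad \max(a_l,b_l)=\max(1,\tau|\l_l|).
$$
This pair is admissible, with $\l_i>0>\l_j$, and $V=N$. Let $u_l=1$ if $\l_l\ge0$ and $u_l=0$ otherwise, and let $S=\p U$. Each face of $S$ omits an index with $b_l\ge1$ and an index with $a_m\ge1$, so $\psi(S)\le N-1$. Each filling of $S$ involves $D\setminus i$ or $D\setminus j$, and both have level $N$.\qed

\subsection{Dimension two}

\begin{prop}\label{two}
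Let $\Lambda=0$. With the notation of Theorem \ref{B}, $E_2=1+\min\{1,\max(0,\varepsilon_+,\varepsilon_-)\}$. If $E_2>1$, it is attained with $|D|=3$ and $S$ equal to $e_l-e_i$ or to $e_l-e_j$.
\end{prop}

\proof
The problem is invariant under $(a,b,\l)\mapsto(b,a,-\l)$, which exchanges $\varepsilon_+$ and $\varepsilon_-$.

{\em Lower bound.} Suppose $\varepsilon_+>0$, so that $q>p_1$. Let $D=\{l,i,j\}$, where $\l_l=p_1$ and $\l_j=-q$, and where $i$ has weight $p_2$ if $p_2>0$, and any positive weight otherwise. Put $\mu=\min(\l_i,q)$ and
$$
(a_l,b_l)=(\mu-p_1,\mu),\qquad (a_i,b_i)=(0,\l_i),\qquad (a_j,b_j)=(q,0).
$$
One of the cycles $e_l-e_i$, $e_l-e_j$ has level $\mu$. Any filling of it involves $\{l,i\}$, of level at least $2\mu$, or $\{l,j\}$, of level at least $\mu+q-p_1$. So $E_2\ge1+\min(1,(q-p_1)/\mu)$. This equals $1+\min(1,\varepsilon_+)$, also when $p_1=p_2=0$.

{\em Upper bound.} Let $\mu=\psi(S)$, $\nu=\nu(S)$ and $\eta=\nu-\mu>0$. By Lemma \ref{basic}, $\eta\le\mu$, and we can rescale so that $\tau=1$. We must show that $\eta/\mu\le\max(\varepsilon_+,\varepsilon_-)$.

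Join two indices of $D$ by an edge if the pair has level less than $\nu$. Call an index {\em light} if it has level at most $\mu$. As $S$ has no filling of level less than $\nu$, there are two light indices in different components of this graph.

Suppose that a light index $l\ne j$ is not joined to $j$. Since $b_l+b_j\le\mu$, this means that $a_l+a_j\ge\nu$. Now $a_l=b_l-\l_l\le\mu-\l_l$ and $a_j\le q$. So
\begin{equation}\label{obs}
\eta\le q-\l_l .
\end{equation}
Symmetrically, if a light index $m\ne i$ is not joined to $i$, then $\eta\le p+\l_m$.

Assume first that two light indices of nonnegative weights lie in different components. Then $\mu\ge p_2$, and (\ref{obs}) applies to one of them. So $\eta\le q-p_1$, and $\eta/\mu\le\varepsilon_+$. The case of two nonpositive weights is symmetric.

Otherwise, there are light indices $l$, $m$ in different components with $\l_l>0>\l_m$. They are not joined, so by symmetry we may assume $b_l+b_m\ge\nu$. Then $b_m\ge\eta>0$. Hence $m\ne j$, so that there are two negative weights, and
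$$
\mu\ge a_m=b_m-\l_m\ge\eta+q_1 .
$$
If $i$ is not light, then $\mu<b_i\le p$. If $i$ is light, it lies in the component of $l$, so it is not joined to $m$, and $\eta\le p+\l_m$. In both cases $\eta\le p-q_1$. Therefore
$$
\frac\eta\mu\le\frac{\eta}{\eta+q_1}\le\frac{p-q_1}{p}\le\varepsilon_- .
$$
\qed

\subsection{Proof of Theorem \ref{B}}

The formulas are given by Remark \ref{full} and Propositions \ref{top}, \ref{codim} and \ref{two}. There remains the assertion on $\delta^2$.

The upper bound follows from $\delta^2\preceq F_2$. If $E_2=1$, there is nothing more to prove. Otherwise, use in paragraph \ref{lower} the extremal data of Proposition \ref{two}. The cycle (\ref{tube}) is then the boundary of a three-dimensional box, in which two opposite faces are placed at one of the heights $t_-$, $0$, the four other faces at the other height, and two vertical annuli are inserted. It is a sphere. A ball that fills it is in particular a filling chain, so the lower bound holds for $\delta^2$.\qed

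\subsection{Proof of Theorem \ref{first} and Corollary \ref{poly}}

The leading eigenvalues of $A_1$ and $A_2$ are $\frac{3+\sqrt5}2$ and $2+\sqrt3$. Their positive powers are irrational and lie in different quadratic fields, so $\theta$ is irrational. By the Gelfond--Schneider theorem, an irrational ratio of logarithms of algebraic numbers is transcendental.

Up to a common factor, $A_1\oplus A_2$ has weights $\pm\theta$ and $\pm1$. In Theorem \ref{B}.3 we get $\varepsilon_\pm=1-\theta$, so $E_2=2-\theta$. In Theorem \ref{B}.2 the minimum is attained at $x=1$, so $N=3-\theta$. Finally $E_4=1$. Since $\delta^k$ is equivalent to $F_k$ for $k\ge3$, this proves Theorem \ref{first}.

Replacing $A_1$ and $A_2$ by powers, we can replace $\theta$ by any rational multiple of it in $(0,1)$. This gives the density statement for $k=2$.

Let $k\ge3$. Let $A$ be the direct sum of $A_1$, of $\lfloor(k-1)/2\rfloor$ copies of $A_2$ and, if $k$ is even, of the matrix $(1)$. Then $n=k+1$. In Theorem \ref{B}.2 the minimum is again attained at $x=1$, and $N=\lfloor k/2\rfloor+2-\theta$. So
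$$
E_k=1+\frac1{\lfloor k/2\rfloor+1-\theta},
$$
which is transcendental. With $A_2$ in place of $A_1$, the same computation gives $E_k=1+1/\lfloor k/2\rfloor$. For $k=2$, this value is attained by $A=A_2\oplus(1)$.\qed

\end{document}
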